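# Quasi-isometry versus commensurability for 3-manifolds glued from hyperbolic pieces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a non-geometric 3-manifold all of whose JSJ pieces are hyperbolic. If one piece is non-arithmetic, we prove that every finitely generated group quasi-isometric to $\pi_1M$ is commensurable with it. This answers a question of Behrstock and Neumann. If all pieces are congruence arithmetic, we prove that the quasi-isometry class of $M$ contains infinitely many commensurability classes. Both results follow from a finite criterion for quasi-isometry that also covers the all-arithmetic case, which their classification excludes.

## 1. Introduction

Let $\mathcal H$ be the class of compact connected orientable 3-manifolds that can be cut, along a nonempty family of disjoint interior tori, into *pieces* whose interiors are complete hyperbolic of finite volume. These tori form the JSJ family.

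Manifolds in $\mathcal H$ are Haken and have no essential annuli, so they are determined by their fundamental groups [Wa, Jo]. Hence two of them have a common finite cover exactly when their groups have isomorphic finite-index subgroups. We then call them *commensurable*. We call two manifolds *quasi-isometric* if their fundamental groups are. We call $M$ *rigid* if every finitely generated group quasi-isometric to $\pi_1M$ is commensurable with $\pi_1M$.

### Previous results

Schwartz [Sc] proved that quasi-isometric cusped hyperbolic 3-manifolds are commensurable. Kapovich and Leeb [KL] proved that quasi-isometries preserve the decomposition into geometric pieces, and Margolis and Nguyen [MN] generalized this to extended admissible groups. Haïssinsky and Luo [HLu] recently classified finitely generated Kleinian groups up to quasi-isometry, but the groups considered here are not Kleinian.

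The best results for $\mathcal H$ are due to Behrstock and Neumann [BN]. They call $M$ an *NAH-manifold* if all its pieces are hyperbolic and at least one is non-arithmetic. (They also allow cutting along Klein bottles, which a double cover removes.) They classify NAH-manifolds up to quasi-isometry by minimal labelled graphs, and they leave two problems open.

1. They prove that quasi-isometric NAH-manifolds are commensurable when the minimal graph is a tree with manifold labels, assuming a cusp covering conjecture that now follows from Wise's work. Whether this holds for all NAH-manifolds, they write, "remains a very interesting open question".
2. They do not treat manifolds whose pieces are all arithmetic, which they call "the essential remaining case".

To my knowledge neither problem has been resolved since.

### New results

**Theorem A.** *Every NAH-manifold is rigid. In particular, two NAH-manifolds are quasi-isometric if and only if they have a common finite cover.*

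For an imaginary quadratic field $K$ with ring of integers $\mathcal O$, put $\Gamma(n)=\ker(\mathrm{SL}_2(\mathcal O)\to \mathrm{SL}_2(\mathcal O/n))$. A piece is *congruence* if its group, after conjugation, contains the image of some $\Gamma(n)$.

**Theorem B.** *Suppose every piece of $M\in\mathcal H$ is congruence. Then $M$ is quasi-isometric to infinitely many pairwise incommensurable manifolds in $\mathcal H$. They are closed if $M$ is closed.*

The fields may vary from piece to piece, and the gluing maps are arbitrary.

**Corollary.** *The double of a cusped orientable hyperbolic 3-manifold $N$ is rigid if and only if $N$ is non-arithmetic.*

Indeed, an arithmetic $N$ is commensurable with a congruence manifold, and commensurable cusped manifolds have commensurable doubles. For example, the double of the figure-eight knot complement is quasi-isometric to infinitely many pairwise incommensurable closed 3-manifolds.

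To state the criterion, call a boundary torus of a piece of $M$ a *side* if it is not in $\partial M$. Each JSJ torus has two sides $s,\bar s$. Put $V_s=V_{\bar s}=H_1(s;\mathbb Q)$.

A *span* from $M$ to $M'$ is a connected manifold $P$ with finite coverings $\pi$ onto a piece of $M$ and $\pi'$ onto a piece of $M'$, such that $\pi^{-1}(\partial M)=\pi'^{-1}(\partial M')$. A boundary torus $c$ of $P$ lying over sides $s,s'$ has the *label*
$$\lambda=(s,s',a),\qquad a=(\pi'|_c)_*(\pi|_c)_*^{-1}\colon V_s\to V_{s'}.$$
The *reverse* label is $\bar\lambda=(\bar s,\bar s',a)$. Let $\deg_\lambda P$ be the total degree of $\pi$ on the tori labelled $\lambda$.

**Theorem C.** *Let $M,M'\in\mathcal H$.*

*(a) They are quasi-isometric if and only if there is a nonempty finite family of spans whose set of labels is closed under reversal.*

*(b) They are commensurable if and only if there is a nonempty finite family of spans $P_i$, with weights $m_i>0$, such that $\sum m_i\deg_\lambda P_i=\sum m_i\deg_{\bar\lambda}P_i$ for every $\lambda$.*

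Finally, "congruence" cannot be weakened to "arithmetic" in Theorem B.

**Theorem D.** *There is a closed rigid manifold in $\mathcal H$ all of whose pieces are arithmetic.*

Theorem C(a) gives a finite certificate for quasi-isometry. I do not bound its size, so no decision algorithm is claimed. Nor do I determine exactly which all-arithmetic manifolds with a non-congruence piece are rigid.

### Method and credit

We use a two-step argument that also appears in [MN, Theorem 1.3 and Corollary 1.6]. A quasi-isometry induces an isomorphism of Bass–Serre trees, with uniform control. A rigidity theorem at each vertex then places the two local groups in a common group of symmetries. This yields commensurability one vertex at a time. For 3-manifolds these steps go back to [KL, Sc, BN].

Here we track how the local symmetries match across edges. When the local symmetry groups are discrete, a weighted count produces a common finite cover. The count is modelled on Leighton's theorem [Le, BK] and especially on its symmetry-restricted form, due to Shepherd and Gardam–Woodhouse [Sh].

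In the congruence case, Hecke correspondences map one piece to $M$ in several ways. A quasi-isometry can choose among them as it spreads through the tree, somewhat as in Cashen's strategies for tubular groups [Ca]. We use this freedom to change a ratio of volumes that is a commensurability invariant.

## 2. Quoted results and a gluing lemma

For $M\in\mathcal H$, let $G=\pi_1M$, let $X$ be the universal cover with a lifted Riemannian metric, and let $T$ be the Bass–Serre tree. Vertices $v$ correspond to *chambers* $X_v$, which cover pieces. Oriented edges $e$ correspond to *walls* $X_e=X_{\bar e}$, which cover JSJ tori. An edge *at* $v$ is an edge starting at $v$. It determines a side $[e]$ of $M$. Primes denote the same objects for $M'$.

We use the following results.

**(F1)** [KL, Theorem 1.1; cf. MN, Theorem 1.3]. For every quasi-isometry $f\colon X\to X'$ there is an isomorphism $\alpha\colon T\to T'$ such that the Hausdorff distance between $f(X_x)$ and $X'_{\alpha x}$ is bounded uniformly over all vertices and edges $x$.

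**(F2)** A finitely generated group quasi-isometric to $G$ has a finite-index subgroup isomorphic to $\pi_1M'$ for some $M'\in\mathcal H$. Modulo a finite normal subgroup, this is [KL, Theorems 1.1 and 1.2]. That subgroup can be avoided, because the group is virtually a compact 3-manifold group [HLe], hence residually finite by [He] and geometrization.

**(F3)** [Sc]. Let $f\colon\Gamma\to\Gamma'$ be a quasi-isometry between non-uniform lattices in $\operatorname{Isom}(\mathbb H^3)$. There is an isometry $g$ such that $g\Gamma g^{-1}\cap\Gamma'$ has finite index in both groups, and $f$ is at finite distance from $\gamma\mapsto g\gamma g^{-1}$ on $\Gamma\cap g^{-1}\Gamma'g$.

**(F4)** (See [MR].) The commensurator of a non-arithmetic lattice in $\operatorname{Isom}(\mathbb H^3)$ is discrete, by a theorem of G. A. Margulis. The orientation-preserving commensurator of $\mathrm{PSL}_2(\mathcal O)$ is $\mathrm{PGL}_2(K)$.

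The next lemma is the cusp covering conjecture of [BN] in dimension three. It is a direct consequence of Wise's work.

**Lemma 2.1.** *Let $P$ be a compact orientable 3-manifold with cusped finite-volume hyperbolic interior. Its boundary tori $c$ have finite-index subgroups $\Lambda_c^0\le\pi_1c$ with the following property. For any finite-index subgroups $\Lambda_c\le\Lambda_c^0$, there is a finite cover of $P$ in which every torus over $c$ corresponds to $\Lambda_c$.*

*Proof.* The group $\pi_1P$ is virtually compact special [Wi]. By the relative special quotient theorem ([Wi, Theorem 15.6], [Ei, Theorem 2]), the $\Lambda_c^0$ can be chosen so that every such quotient $\pi_1P/\langle\!\langle\bigcup_c\Lambda_c\rangle\!\rangle$ is virtually special, hence residually finite. By the Dehn filling theorem [Os, Theorem 1.1], after shrinking the $\Lambda_c^0$, the finite groups $\pi_1c/\Lambda_c$ embed in this quotient. Choose a finite quotient in which they still embed, and take the associated regular cover. ∎

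A *tile system* consists of the following data:

- a finite set of labels with a fixed-point-free involution $\lambda\mapsto\bar\lambda$;
- two-dimensional rational vector spaces $W_\lambda=W_{\bar\lambda}$, each with a reference lattice of covolume one;
- finitely many *tiles* $P_i$, which are connected manifolds as in Lemma 2.1;
- for some boundary tori $c$ of each tile (at least one), a label $\lambda$ and an isomorphism $\mu_c\colon H_1(c;\mathbb Q)\to W_\lambda$, called the *marking*.

The *area* of $c$ is the covolume of $\mu_cH_1(c;\mathbb Z)$. Let $\operatorname{area}_\lambda P$ be the total area of the tori of $P$ labelled $\lambda$. Finite covers inherit labels and markings, and $\operatorname{area}_\lambda$ is multiplied by the degree.

An *assembly* is a manifold in $\mathcal H$ obtained from finite covers of tiles by gluing all labelled tori in pairs. A torus $c$ labelled $\lambda$ must be glued to a torus $c'$ labelled $\bar\lambda$, by a diffeomorphism inducing $\mu_{c'}^{-1}\mu_c$.

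**Lemma 2.2.** *An assembly exists if there are weights $m_i>0$ with $\sum m_i\operatorname{area}_\lambda P_i=\sum m_i\operatorname{area}_{\bar\lambda}P_i$ for all $\lambda$.*

*Proof.* The equations have rational coefficients, so we may take the $m_i$ rational. Choose lattices $\Lambda_\lambda=\Lambda_{\bar\lambda}\subset W_\lambda$ contained in $\mu_c\Lambda_c^0$ for every $c$ labelled $\lambda$ or $\bar\lambda$. Lemma 2.1 gives covers $\hat P_i\to P_i$, of degrees $d_i$, in which every torus labelled $\lambda$ has marked lattice exactly $\Lambda_\lambda$.

Take $Nm_i/d_i$ copies of $\hat P_i$, where $N$ clears denominators. The number of tori labelled $\lambda$ is
$$\frac{N\sum_i m_i\operatorname{area}_\lambda P_i}{\operatorname{covol}\Lambda_\lambda},$$
which equals the number labelled $\bar\lambda$. Pair these tori off. Each $\mu_{c'}^{-1}\mu_c$ is an isomorphism of integral homology, so it is induced by a diffeomorphism. Glue, take a component, and pass to the orientation cover if necessary. ∎

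## 3. Proof of Theorem C

### Part (b)

Suppose $Z$ is a common finite cover. The preimages of the two JSJ families are both JSJ families of $Z$, so after an isotopy they coincide. The pieces of $Z$ are then spans, and the equations hold with all weights equal to one.

Conversely, regard the given spans as tiles, with $W_{(s,s',a)}=V_s$, reference lattice $H_1(s;\mathbb Z)$, and markings $\pi_*$. Then $\operatorname{area}_\lambda=\deg_\lambda$, so Lemma 2.2 gives an assembly $Z$.

On each gluing torus, the two maps $\pi$ from the two sides induce the same map on homology. They therefore differ by precomposition with a diffeomorphism isotopic to the identity. After a change in a collar, they agree. The two sides map to opposite sides in $M$, so the maps $\pi$ combine to a finite covering $Z\to M$. Since $\pi'_*=a\pi_*$ with the same $a$ on both sides, the same argument gives a finite covering $Z\to M'$. ∎

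### Rational isomorphisms

Let $H_v\cong\mathbb H^3$ be the interior of $X_v$ with its complete hyperbolic metric. The stabilizer $G_v$ is a lattice in $\operatorname{Isom}(H_v)$. Each edge $e$ at $v$ gives a parabolic point $\xi_e\in\partial H_v$ with stabilizer $G_e\cong\mathbb Z^2$. The space $V_e=G_e\otimes\mathbb Q$ is canonically identified with $V_{[e]}$.

A *rational isomorphism* from $M$ to $M'$ is an isomorphism $\alpha\colon T\to T'$, together with isometries $\alpha_v\colon H_v\to H'_{\alpha v}$, satisfying the following conditions.

- **(R1)** The lattices $\alpha_vG_v\alpha_v^{-1}$ and $G'_{\alpha v}$ intersect in a finite-index subgroup of each.
- **(R2)** We have $\alpha_v\xi_e=\xi_{\alpha e}$ for every edge $e$ at $v$.
- **(R3)** Let $\alpha_e\colon V_e\to V_{\alpha e}$ be the linear map induced by conjugation by $\alpha_v$, for $e$ at $v$. Then $\alpha_e=\alpha_{\bar e}$.

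Rational isomorphisms can be composed and inverted. Each element of $G$ gives a rational automorphism of $M$.

Each $\alpha_v$ defines a span: take
$$H_v/(G_v\cap\alpha_v^{-1}G'_{\alpha v}\alpha_v)$$
and add a torus at infinity to each cusp. The two coverings are induced by the identity and by $\alpha_v$. The labels of this span are the triples $([e],[\alpha e],\alpha_e)$ for $e$ at $v$. Up to isomorphism, the span depends only on the double coset $G'\alpha_vG$.

**Proposition 3.1.** *A quasi-isometry $f\colon X\to X'$ induces a rational isomorphism whose isometries $\alpha_v$ lie in finitely many double cosets.*

*Proof.* Let $\alpha$ be given by (F1). At each vertex, $f$ induces a coarse equivalence $G_v\to G'_{\alpha v}$. This is a quasi-isometry, since both groups are finitely generated. By (F3) we obtain $\alpha_v$ satisfying (R1). Put $\phi_v(\gamma)=\alpha_v\gamma\alpha_v^{-1}$, defined on $G_v\cap\alpha_v^{-1}G'_{\alpha v}\alpha_v$. For each fixed $x\in X$, (F3) gives
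$$\sup_\gamma d\big(f(\gamma x),\phi_v(\gamma)f(x)\big)<\infty. \tag{1}$$

Let $e$ run from $v$ to $w$. By (1) and (F1), $\phi_v$ sends a finite-index subgroup of $G_e$ into a bounded neighbourhood of $G'_{\alpha e}$. It therefore sends a smaller finite-index subgroup into $G'_{\alpha e}$. This proves (R2).

Applying (1) at both $v$ and $w$ shows that $\phi_v-\phi_w$ is a bounded homomorphism from a finite-index subgroup of $G_e$ to $G'_{\alpha e}\cong\mathbb Z^2$. It is therefore zero, which proves (R3).

For finiteness, fix orbit representatives $v_0\in T$ and $v_0'\in T'$, a point $x_0\in X_{v_0}$, and three edges at $v_0$. Suppose $v=\gamma v_0$ and $\alpha v\in G'v_0'$. By (F1) and cocompactness, there is $\gamma'\in G'$ with $\gamma'\alpha v=v_0'$ and with $\gamma'f(\gamma x_0)$ in a bounded set independent of $v$.

The map $\gamma'f\gamma$ has the same constants as $f$. So $\gamma'\alpha\gamma$ sends the three chosen edges to edges whose walls meet a fixed bounded set. There are finitely many such walls. An isometry of $\mathbb H^3$ is determined up to two choices by the images of three ideal points. Hence there are finitely many possibilities for $\gamma'\alpha_v\gamma$. ∎

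### Part (a)

Given a quasi-isometry, Proposition 3.1 supplies a finite family of spans. Its labels are closed under reversal by (R3).

For the converse we use an inductive construction as in [BN, §4]. Fix flat structures on the JSJ tori, so that each wall over $s$ is an affine plane with translation space $V_s\otimes\mathbb R$. Below, "uniform" bounds depend only on the metrics and on the finite family of spans.

Lifting the two coverings of a span to universal covers gives diffeomorphisms $h=\tilde\pi'\tilde\pi^{-1}\colon X_v\to X'_{v'}$, which we call *lifts*. They are uniformly bilipschitz for the path metrics of the chambers, and they induce bijections on walls.

If a wall $E$ of $X_v$ has label $(s,s',a)$, then $h|_E$ is equivariant, via $a$, for a finite-index group of deck translations. Thus $h|_E$ differs from an affine map with linear part $a$ by a periodic map. Since there are finitely many tori in the family,
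$$|h(x)-h(y)-a(x-y)|\le C\qquad(x,y\in E) \tag{2}$$
with $C$ uniform.

Choose any lift at one root vertex and proceed outwards in $T$. Suppose $h_v\colon X_v\to X'_{v'}$ has been chosen, and $X_w$ is a new chamber across a wall $E$ with label $\lambda$. Put $E'=h_v(E)$, and let $X'_{w'}$ be the other chamber containing $E'$.

Some span has a torus labelled $\bar\lambda$. It has a lift $h_w\colon X_w\to X'_{w'}$ taking $E$ to $E'$ with that label. Compose $h_w$ with a deck translation of $E'$ so that $h_w$ and $h_v$ are uniformly close at one point of $E$. By (2), they are uniformly close on all of $E$. Their inverses are then uniformly close on $E'$.

The map $v\mapsto v'$ is locally bijective, so it is an isomorphism of trees. The $h_v$ define a map $f\colon X\to X'$, with either value chosen on each wall. The $h_v^{-1}$ similarly define $\bar f$, and both composites are at bounded distance from the identity.

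It remains to see that $f$ and $\bar f$ are coarsely Lipschitz. Choose $\varepsilon>0$ less than the distance between any two distinct walls. A path of length at most $\varepsilon$ meets at most one wall. If it meets one, split it at its first and last points on that wall. The outer subpaths lie in chambers. The two splitting points are uniformly close within the wall, by cocompactness. So the images of the endpoints are uniformly close. As $X$ is geodesic, $f$ is coarsely Lipschitz, and the same argument applies to $\bar f$. ∎

## 4. Proof of Theorem A

Let $\mathcal A$ be the group of all rational automorphisms of $M$. Define the local group
$$B_v=\{\beta_v:\beta\in\mathcal A,\ \beta v=v\}\le\operatorname{Isom}(H_v).$$
It contains and commensurates $G_v$.

For $e$ at $v$, let $B_e$ be the stabilizer of $\xi_e$ in $B_v$. Let $L_e$ be its image in $\mathrm{GL}(V_e)$, and let $U_e$ be the kernel. If we place $\xi_e$ at infinity, then $B_e$ acts on $\mathbb C$ by similarities, $L_e$ is its group of linear parts, and $U_e$ is its group of translations.

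By (R2), $L_e=\{\beta_e:\beta\in\mathcal A,\ \beta e=e\}$. So (R3) gives
$$L_e=L_{\bar e}. \tag{3}$$

The next lemma adapts an argument from [BN, §4].

**Lemma 4.1.** *For $e$ at $v$, the group $B_v$ is discrete if and only if $L_e$ is finite. Hence if one local group is discrete, all are.*

*Proof.* If $B_v$ is discrete, then $G_v$ has finite index in it. So $G_e\le U_e$ has finite index in $B_e$, and $L_e$ is finite.

Conversely, suppose $L_e$ is finite. Then $B_e$ preserves each horoball centred at $\xi_e$. The $B_v$-orbit of one such horoball therefore contains exactly one horoball at each point of $B_v\xi_e$. These points are parabolic for $G_v$. So the family is a finite union of $G_v$-orbits of cusp horoballs, and it is locally finite. An element of $B_v$ close enough to the identity must preserve each of three given horoballs in the family, and so is the identity.

The last assertion follows from (3) and the connectedness of $T$. ∎

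A non-arithmetic piece has a discrete local group by (F4). So Theorem A follows from the next proposition.

**Proposition 4.2.** *If some $B_v$ is discrete, then $M$ is rigid.*

*Proof.* By (F2), it suffices to show that any $M'\in\mathcal H$ quasi-isometric to $M$ is commensurable with it. Use Proposition 3.1 to identify $T'$ with $T$, and to identify the corresponding hyperbolic spaces and edge vector spaces. Then $G$ and $G'$ both act through $\mathcal A$.

By Lemma 4.1, each $B_v$ contains both $G_v$ and $G'_v$ with finite index. Each $U_e$ is a lattice in $V_e$ containing $G_e$ and $G'_e$. Put
$$\rho(e)=\frac{\operatorname{covol}U_{\bar e}}{\operatorname{covol}U_e}=\frac{[U_e:G_e]}{[U_{\bar e}:G_e]}=\frac{[U_e:G'_e]}{[U_{\bar e}:G'_e]}.$$
This function is $\mathcal A$-invariant. Indeed, by (R3), the single linear map $\beta_e$ carries $U_e$ to $U_{\beta e}$ and $U_{\bar e}$ to $U_{\beta\bar e}$.

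*Step 1: the weights.* Define the positive $\mathcal A$-invariant function
$$\delta(v)=\sum_{u\in G\backslash\mathcal Av}[B_u:G_u].$$
We claim that for $e$ from $v$ to $w$,
$$\delta(v)=\rho(e)\,\delta(w). \tag{4}$$

For $u\in\mathcal Av$, the edges of $\mathcal Ae$ at $u$ form a single $B_u$-orbit. By the double coset formula, $[B_u:G_u]$ is the sum of $[B_f:G_f]$ over representatives $f$ of the $G_u$-orbits of these edges. Summing over $u$ and using (3),
$$\delta(v)=\sum_{f\in G\backslash\mathcal Ae}|L_f|\,[U_f:G_f]=\rho(e)\sum_{f\in G\backslash\mathcal Ae}|L_{\bar f}|\,[U_{\bar f}:G_f]=\rho(e)\,\delta(w).$$

*Step 2: the spans.* Let $v$ range over representatives of the $G$-orbits of vertices, and $v'$ over representatives of the $G'$-orbits. Put
$$I(v,v')=\{\beta_v:\beta\in\mathcal A,\ \beta v=v'\}.$$
This set is empty or a single coset $B_{v'}g$, so $G'_{v'}\backslash I(v,v')$ is finite. Take one span for each double coset in $G'_{v'}\backslash I(v,v')/G_v$, and give it weight $1/\delta(v)$. This is a nonempty finite family.

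*Step 3: the equations.* Fix a label $\lambda=(s,s',a)$. Represent $s$ by an edge $e$ from $v$ to $w$, and represent $s'$ by an edge $e'$ at $v'$. The label occurs in the family exactly when some $\beta\in\mathcal A$ has $\beta e=e'$ and $\beta_e=a$. By (R3), this holds for $\lambda$ exactly when it holds for $\bar\lambda$. Suppose it holds.

The union of the spans for $(v,v')$ is the cover of $H_v/G_v$ whose fibre is the right $G_v$-set $G'_{v'}\backslash I(v,v')$. Consider the fibre over a point in the cusp $s$, represented by a point of $H_v$ in a horoball at $\xi_e$. A coset lies in a cusp labelled $\lambda$ exactly when it has a representative $g$ that sends $\xi_e$ to $\xi_{e'}$ and induces $a$. Such a representative is unique up to $G'_{e'}$, and the set of all such $g$ is one coset of $U_{e'}$.

Hence the weighted degree of $\lambda$ is $[U_{e'}:G'_{e'}]/\delta(v)$. Likewise, that of $\bar\lambda$ is $[U_{\bar e'}:G'_{e'}]/\delta(w)$. These are equal by (4), because $\rho(e')=\rho(e)$. Theorem C(b) completes the proof. ∎

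## 5. Proof of Theorem B

After passing to a double cover in which the pieces lift homeomorphically, we may assume that the dual graph of $M$ is bipartite. Colour the pieces black and white accordingly, and put
$$\theta(M)=\frac{\text{total hyperbolic volume of the black pieces}}{\text{total hyperbolic volume of the white pieces}}.$$
This ratio is unchanged in finite covers, and the colouring is unique up to interchange. By uniqueness of the JSJ family and Mostow–Prasad rigidity, $\{\theta,\theta^{-1}\}$ is a commensurability invariant of such manifolds.

In this section $v$ indexes the pieces $M_v$ of $M$, with groups $\Gamma_v$ and fields $K_v$. Choose one integer $n$, divisible by all the discriminants, such that each $\Gamma_v$ contains the image of the group $\Gamma(n)$ for $K_v$.

Let $p\equiv-1\pmod n$ be prime, and put $q=p^2$. There are infinitely many such primes. Each is inert in every $K_v$, because the quadratic character of an imaginary quadratic field is odd.

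We construct $M^{(p)}\in\mathcal H$, quasi-isometric to $M$, with
$$\theta(M^{(p)})=\frac{3q}{2q+1}\,\theta(M). \tag{5}$$
These ratios are distinct for distinct $p$, so (5) proves Theorem B.

### 5.1 Three coverings of a piece

Fix $v$, and write $K=K_v$ and $\mathcal O$ for its ring of integers. Let $\mathcal O_{(p)}$ be the localization at $p$. It is a discrete valuation ring with residue field $\mathbb F_q$. For $z\in K^2$, let $\operatorname{val}z$ be the minimum of the valuations of its coordinates. Put
$$\Delta=\{g\in\mathrm{SL}_2(\mathcal O[1/p]):g\equiv I\bmod n\}.$$
For $g\in\Delta$ and $\xi=[z]\in\mathbb P^1(K)$, put $\nu(g,\xi)=\operatorname{val}(gz)-\operatorname{val}z$.

**Lemma 5.1.** *With $\nu=\nu(g,\xi)$, there is $\gamma\in\Gamma(n)$ such that $gz=(-p)^\nu\gamma z$.*

*Proof.* Let $L=Kz\cap\mathcal O^2$. The quotient $\mathcal O^2/L$ is torsion-free, hence projective, so $\mathcal O^2=L\oplus L'$. Let $h$ act by $(-p)^\nu$ on $KL$ and by $(-p)^{-\nu}$ on $KL'$. Since $-p\equiv1\pmod n$, we have $h\in\Delta$. Replacing $g$ by $gh^{-1}$, we may assume $\nu=0$.

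Rescale $z$ and extend it to a basis $z,z'$ of $\mathcal O_{(p)}^2$. The vector $gz$ is primitive and $\det g=1$. So there is $t_0\in K$ such that $gz'+t\,gz\in\mathcal O_{(p)}^2$ for all $t\in t_0+\mathcal O_{(p)}$.

Let $u_t$ fix $z$ and send $z'$ to $z'+tz$. For some integer $m\ge1$, we have $u_t\in\Delta$ for all $t\in m\mathcal O[1/p]$. This set is $p$-adically dense in $K$, so it contains some $t\in t_0+\mathcal O_{(p)}$. Then $\gamma=gu_t$ lies in $\Delta$ and is integral at $p$. Thus $\gamma\in\Gamma(n)$ and $\gamma z=gz$. ∎

Write points of the projective line as $z_1/z_2$. The set $\mathbb P^1(\mathcal O/p^2)$ has $q(q+1)$ elements. Define three disjoint subsets of it:
$$R_1=\{r:r\not\equiv0\bmod p\},\qquad R_2=\{0\},\qquad R_3=\{np\}.$$
The set $R_1$ includes the points reducing to $\infty$, and $|R_1|=q^2$. Let $\chi_j(\xi)$ be $1$ if the residue of $\xi$ modulo $p^2$ lies in $R_j$, and $0$ otherwise.

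Consider the following elements of $\Delta$:
$$g_1=I,\qquad g_2=\begin{pmatrix}-1/p&0\\0&-p\end{pmatrix},\qquad g_3=g_2\begin{pmatrix}1&-np\\0&1\end{pmatrix}.$$
We claim that
$$\nu(g_j,\xi)=\chi_j(\xi)-\chi_1(\xi). \tag{6}$$

This is trivial for $j=1$. Let $j=2$. If $\chi_1(\xi)=1$, a primitive vector for $\xi$ has unit first coordinate, so $\nu=-1$. Otherwise take $z=(\xi,1)$. Then $\nu=\min(\operatorname{val}\xi-1,1)$, which is $1$ on $R_2$ and $0$ elsewhere. The case $j=3$ follows, because translation by $-np$ preserves $\operatorname{val}$ and $R_1$, and carries $R_3$ to $R_2$.

Let $P_v$ be $\mathbb H^3/\Gamma(np^2)$ with its cusps compactified. Since $g_j\Gamma(np^2)g_j^{-1}\subset\Gamma(n)$, each $g_j$ induces a finite covering $\pi_j\colon P_v\to M_v$. Each boundary torus $c$ of $P_v$ has a well-defined residue in $\mathbb P^1(\mathcal O/p^2)$, so $\chi_j(c)$ is defined. Let $D_v=\deg\pi_1$.

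**Lemma 5.2.**

*(i) For every boundary torus $c$, we have $\pi_j(c)=\pi_1(c)$, and on $H_1(c;\mathbb Q)$,*
$$(\pi_j)_*=q^{\chi_j(c)-\chi_1(c)}(\pi_1)_*.$$

*(ii) Fix a side $s$ of $M_v$ and a residue $r$. The tori over $s$ with residue $r$ have total $\pi_1$-degree $D_v/(q(q+1))$.*

*Proof.* (i) Let $\xi=[z]$ represent $c$, and apply Lemma 5.1 to $g_j$. Then $g_j\xi=\gamma\xi$ with $\gamma\in\Gamma(n)$, so the two image cusps agree. The matrix $\gamma^{-1}g_j$ has determinant one and eigenvalue $(-p)^\nu$ on $z$. Conjugation by it therefore multiplies the unipotent group at $\xi$ by $p^{2\nu}=q^\nu$. Now use (6).

(ii) The group $\Gamma(n)$ acts on $P_v$ by deck transformations of $\pi_1$. Its image modulo $p^2$ contains all elementary matrices, since $p\nmid n$. It is therefore transitive on residues, so all residues contribute equally to the degree $D_v$ over $s$. ∎

### 5.2 The tiles

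Use labels $(s,\text{special})$ and $(s,\text{ordinary})$ for the sides $s$ of $M$. Reversal replaces $s$ by $\bar s$. The associated vector space is $V_s$, with reference lattice $H_1(s;\mathbb Z)$.

For $k=1,2,3$, define a tile $P_{v,k}$ with underlying manifold $P_v$. Tori over $\partial M$ are unlabelled. A torus $c$ over a side $s$ is labelled and marked as follows.

- If $k=1$, it is ordinary, and $\mu_c=(\pi_1)_*$.
- If $k=2$ or $3$, it is special when its residue lies in $R_1\cup\dots\cup R_k$, and ordinary otherwise. Its marking is $\mu_c=q^{-\chi_1(c)}(\pi_1)_*$.

Multiplying a marking by $q^{-1}$ multiplies area by $q^{-2}$. So for $k=2,3$, the $q^2$ residues in $R_1$ together contribute the same area as any single other residue. By Lemma 5.2(ii), the areas over each side of $M_v$, in units of $D_v/(q(q+1))$, are as follows.

| Tile | Special area | Ordinary area |
|---|---|---|
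| $P_{v,1}$ | $0$ | $q(q+1)$ |
| $P_{v,2}$ | $2$ | $q-1$ |
| $P_{v,3}$ | $3$ | $q-2$ |

For black $v$, use $P_{v,2}$ with weight $3q/D_v$. For white $w$, use $P_{w,3}$ with weight $2q/D_w$ and $P_{w,1}$ with weight $1/D_w$. The equations of Lemma 2.2 become
$$3q\cdot2=2q\cdot3,\qquad 3q(q-1)=2q(q-2)+q(q+1),$$
and both hold. Let $M^{(p)}$ be an assembly. It is closed if $M$ is, and it inherits a bipartite colouring.

### 5.3 The volume ratio

Let $d_{v,k}$ be the total degree over $M_v$, via $\pi_1$, of the pieces of $M^{(p)}$ of type $P_{v,k}$. Glued tori have equal areas. So whenever a black piece $v$ and a white piece $w$ are adjacent in $M$,
$$2d_{v,2}=3d_{w,3},\qquad (q-1)d_{v,2}=(q-2)d_{w,3}+q(q+1)d_{w,1}.$$
Thus $d_{w,3}=\frac23d_{v,2}$ and $d_{w,1}=\frac1{3q}d_{v,2}$.

Since $M$ is connected, all the $d_{v,2}$ equal one number $d>0$. The black volume of $M^{(p)}$ is therefore $d$ times that of $M$. Its white volume is $d(2q+1)/(3q)$ times that of $M$. This proves (5).

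### 5.4 The quasi-isometry

Let $Q$ be a piece of $M^{(p)}$ of type $P_{v,k}$. For each $j\le k$, form a span from $M^{(p)}$ to $M$ using the identity of $Q$ and the covering $Q\to P_v\xrightarrow{\pi_j}M_v$.

Let $c$ be a side of $Q$ lying over $s$. Lemma 5.2(i) determines its label in these spans.

- If $c$ is ordinary, the label is $(c,s,\mu_c)$ for every $j\le k$.
- If $c$ is special, its residue lies in $R_i$ for exactly one $i\le k$. The label is $(c,s,q\mu_c)$ for $j=i$, and $(c,s,\mu_c)$ for $j\ne i$. Both labels occur, because $k\ge2$.

The opposite side $\bar c$ lies over $\bar s$. It is special exactly when $c$ is, and $\mu_{\bar c}=\mu_c$ under the gluing. Hence the labels of this finite family are closed under reversal. By Theorem C(a), $M^{(p)}$ is quasi-isometric to $M$. ∎

## 6. Proof of Theorem D

We use two further results. Let $S$ be a nonempty finite set of finite primes of an imaginary quadratic field, and let $\mathcal O_S$ be the ring of $S$-integers.

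- The upper and lower elementary matrices with off-diagonal entry in a given nonzero ideal of $\mathcal O_S$ generate a finite-index subgroup of $\mathrm{SL}_2(\mathcal O_S)$ [Va, Li].
- Every finite-index subgroup of $\mathrm{SL}_2(\mathcal O_S)$ contains a principal congruence subgroup [Se].

**Lemma 6.1.** *If $G_v$ is commensurable with $\mathrm{PSL}_2(\mathcal O)$ and $B_v$ is not discrete, then $B_v$ contains the image of some $\Gamma(n)$.*

*Proof.* The conclusion is unaffected by conjugation in $\mathrm{PGL}_2(K)$. So we may assume that $\xi_e=\infty$ for some edge $e$ at $v$, and that $\gamma\infty=0$ for some $\gamma\in G_v$.

By Lemma 4.1, $L_e$ is infinite. By (F4), $B_v$ therefore contains a map $z\mapsto az+b$ with $a\in K^\times$ outside the finite group $\mathcal O^\times$. It also contains the translations by $m\mathcal O$ for some $m\ge1$. Hence it contains the translations by $m\mathcal O[a,a^{-1}]=m\mathcal O_S$, where $S\ne\varnothing$ is the set of primes at which $a$ is not a unit.

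Conjugating by $\gamma$ gives the lower elementary matrices with entry in a nonzero fractional ideal of $\mathcal O_S$. The two quoted results now apply. ∎

Choose a torsion-free finite-index subgroup $\Gamma_1\le\mathrm{PSL}_2(\mathbb Z[i])$ that surjects onto a nonabelian free group [CLR]. It then has a surjection $\varphi$ onto the alternating group $A_7$. Put $\Gamma=\ker\varphi$, and fix a parabolic point $\xi$. The stabilizer of $\xi$ in $\Gamma_1$ is abelian, so it does not surject onto $A_7$. Hence $\Gamma\xi\ne\Gamma_1\xi$.

We claim that no $\Gamma(n)$ preserves $\Gamma\xi$. Identify $\Gamma(n)$ with its projective image. The subgroup $\varphi(\Gamma_1\cap\Gamma(n))$ is normal in $A_7$. If it were trivial, $A_7$ would be a subquotient of $\mathrm{SL}_2(\mathbb Z[i]/n)$, hence of $\mathrm{PSL}_2$ of a finite field. Dickson's list of the subgroups of these groups excludes this. So $(\Gamma_1\cap\Gamma(n))\Gamma=\Gamma_1$. If $\Gamma(n)$ preserved $\Gamma\xi$, then so would $\Gamma_1$, which is false. This proves the claim.

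Let $N$ be the compactification of $\mathbb H^3/\Gamma$, and let $c$ be the torus corresponding to $\xi$. It is not the only boundary torus. Double $N$ along all the others, and glue a figure-eight knot complement to each of the two copies of $c$. The result is a closed manifold $M\in\mathcal H$ with all pieces arithmetic.

The figure-eight complement is arithmetic over $\mathbb Q(\sqrt{-3})$, so it is not commensurable with $N$. By (R1) and (R2), the local group $B_v$ of a copy of $N$ preserves the set of parabolic points facing figure-eight pieces. This set is $\Gamma\xi$. By the claim and Lemma 6.1, $B_v$ is discrete. Proposition 4.2 shows that $M$ is rigid. ∎
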